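\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\newtheorem*{question}{Question}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Hy}{\mathbf{H}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\St}{\operatorname{St}}

\title[Filling-Invariants at Infinity of Every Degree]
{Closed Manifolds of Nonpositive Curvature with Filling-Invariants at Infinity of Every Polynomial Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\setcounter{section}{-1}

\section{Introduction}

The cost of getting around a large ball is one of the simplest measurements that can be made on the universal cover $X$ of a closed Riemannian manifold of nonpositive curvature. Brady and Farb \cite{BF} turned it into a sequence of quasi-isometry invariants. Roughly, $\dv_k(X)$ is the volume needed to fill a $k$-sphere of volume about $r^k$, lying at distance $r$ from a basepoint, by a ball which stays far from the basepoint. Thus $\dv_0$ is the divergence of geodesics. This paper is about which growth rates the $\dv_k$ can have, and what these rates detect.

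Gromov \cite{Gr} expected that in nonpositive curvature geodesics would diverge either linearly or exponentially. Gersten \cite{Ge1,Ge2} found that the quadratic rate also occurs. By his work, that of Kapovich and Leeb \cite{KL}, and geometrization, these three are the only rates for closed nonpositively curved manifolds of dimension at most three. Singular CAT(0) complexes with divergence of every polynomial degree were later built by Macura \cite{Ma}, Behrstock and Dru\c{t}u \cite{BD}, and Dani and Thomas \cite{DT}. Riemannian examples are much scarcer, and even a closed locally CAT(0) $4$-manifold need not carry a Riemannian metric of nonpositive curvature \cite{DJL}. To our knowledge no fourth rate has been known for a closed Riemannian manifold of nonpositive curvature, in any dimension.

Our main result (Theorem \ref{main} and Corollary \ref{allk}) is that every degree occurs.

\begin{quote}\em
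For every integer $d\ge2$ there is a closed Riemannian $4$-manifold of nonpositive sectional curvature whose universal cover has $\dv_0\asymp r^d$. For all integers $k\ge0$ and $d\ge k+1$ there is such a manifold, of dimension $k+4$, with $\dv_k\asymp r^d$.
\end{quote}

Four is the least dimension in which this can happen for $\dv_0$. The $4$-manifolds are far from being graph manifolds: their curvature is strictly negative on an open dense set. They are made from right-angled hyperbolic polytopes by a smooth version of the blow-up construction of Abresch and Schroeder \cite{AS}. A theorem of Levcovitz \cite{Lev} converts their divergence into the running time of a spreading process on the facets of the polytope. We arrange the faces to be blown up so that this process runs for any prescribed time.

Brady and Farb asked for the values of $\dv_k$ on a symmetric space, and whether they detect its rank $\nu$. Leuzinger \cite{Leu} showed that $\dv_{\nu-1}$ is exponential. Hindawi \cite{Hi} treated $k=1$ and $k\ge\nu$, and so detected the rank. Wenger \cite{We} showed that a homological version detects the maximal dimension of a flat in any proper cocompact CAT(0) space. We compute the remaining range $k\le\nu-2$, and do so for all closed manifolds (Theorem \ref{rank}).

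\begin{quote}\em
If a closed nonpositively curved manifold has geometric rank $\nu$, then $\dv_k\asymp r^{k+1}$ for $k\le\nu-2$. Unless the manifold is flat, $\dv_{\nu-1}$ grows at least like $r^{\nu+1/2}$.
\end{quote}

So the first index at which $\dv_k$ exceeds the Euclidean rate is $\nu-1$. Our examples show that the polynomial degrees which occur at this index are exactly the integers greater than $\nu$.

Section \ref{def} fixes the definitions. Section \ref{trunc} builds the metrics, and Section \ref{degree} proves the main theorem in dimension four. Section \ref{slide} passes to higher $k$, and Section \ref{flow} deals with the rank. What remains open is listed in Section \ref{questions}.

\section{Definitions and Growth Rates}
\label{def}

Let $X$ be a Hadamard manifold of dimension $n$ with basepoint $x_0$. Write $S(r)$, $B(r)$ and $B(r)^\circ$ for the sphere, closed ball and open ball of radius $r$ about $x_0$. The volume of a Lipschitz map is the integral of its Jacobian; a map of $S^0$ has volume $2$. For $0\le k\le n-2$, $0<\rho\le1$ and $A>0$, put
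\[
\delta^k_{\rho,A}(r)=\sup_f\,\inf_{\widehat f}\,\vol_{k+1}(\widehat f).
\]
Here $f:S^k\to S(r)$ runs over Lipschitz maps of volume at most $Ar^k$, and $\widehat f:B^{k+1}\to X\setminus B(\rho r)^\circ$ runs over Lipschitz extensions of $f$. This family of functions is $\dv_k(X)$.

We write $\dv_k(X)\asymp r^d$ if there are $\rho_0$ and $A_0$ such that, whenever $\rho\le\rho_0$ and $A\ge A_0$, the ratio $\delta^k_{\rho,A}(r)/r^d$ lies between two positive constants for all large $r$. The lower bound alone is written $\dv_k(X)\succeq r^d$. For universal covers of closed manifolds, $\dv_k$ is a quasi-isometry invariant up to an additive term of order $r^{k+1}$ \cite{BF}. So for $d\ge k+1$ the degree is an invariant of the fundamental group, and the basepoint does not matter. For $k=0$ we recover the divergence of the fundamental group in the sense of \cite{Ge1}.

The letters $c$ and $C$ denote positive constants which do not depend on $r$ or on the sphere being filled. Two facts will be used without comment. A homotopy on $[0,1]$ which moves points with speed at most $L$, through maps of volume at most $V$, has volume at most $LV$. Also, geodesic contraction toward a point of $X$, and motion at unit speed toward a point at infinity, do not increase distances.

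\section{Truncating Right-Angled Polytopes}
\label{trunc}

In this section we produce a supply of right-angled Coxeter groups which act properly and cocompactly on Hadamard $4$-manifolds. For a finite graph $\Gamma$, let $W_\Gamma$ be the group generated by one involution for each vertex, with the relations that adjacent vertices commute.

Let $P\subset\Hy^4$ be a compact right-angled polytope, and let $L$ be the dual triangulation of $S^3$. Vertices of $L$ are facets of $P$, and edges of $L$ are $2$-faces of $P$. The complex $L$ is flag. It has no induced $4$-cycle, since the reflection group of $P$ contains no $\Z^2$.

A {\em marking} is a set $E$ of edges of $L$, no two of which lie in a common triangle. Two marked edges {\em cross} if together they span a tetrahedron. The corresponding $2$-faces then meet orthogonally at a single vertex of $P$; otherwise they are disjoint.

Define a graph $\Gamma(L,E)$ as follows. Its vertices are the vertices of $L$ and the marked edges. Two of these, $\sigma$ and $\tau$, are adjacent if $\sigma\cup\tau$ spans a simplex of $L$, with one exception: the two ends of a marked edge are not adjacent. This is the $1$-skeleton of $L$ after all the marked edges have been subdivided.

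\begin{theorem}[truncation is Riemannian]
\label{metric}
For every marking $E$, a subgroup of finite index in $W_{\Gamma(L,E)}$ is the fundamental group of a closed smooth Riemannian $4$-manifold whose sectional curvatures are nonpositive, and are negative on an open dense set.
\end{theorem}

\begin{proof}
Near a marked face $V$, let $x_V$ be the hyperbolic sine of the distance to $V$, and let $\theta_V\in[0,\pi/2]$ be the angle around $V$. Let $\widehat P$ be the manifold with corners obtained by keeping $\theta_V$ as a coordinate at $x_V=0$. This replaces each $V$ by a new facet, which separates the two facets containing $V$. The space $\widehat P$ is a ball, and the adjacency graph of its facets is $\Gamma(L,E)$.

Fix a small $\epsilon>0$. Choose a smooth, positive, even, convex function $\varphi$ with $\varphi(x)=|x|$ for $|x|\ge\epsilon$ and $\varphi'(x)>0$ for $x>0$. Give $\widehat P$ the metric
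\[
g=g_{\Hy^4}+\sum_V\bigl(\varphi(x_V)^2-x_V^2\bigr)\,d\theta_V^2 .
\]
Since $\epsilon$ is small, at most two terms of the sum are nonzero near any point, and two such terms come from crossing faces.

For two orthogonal planes meeting at a point, write the hyperboloid model of $\Hy^4$ as the set of points
\[
(z,\ x_1\cos\theta_1,\ x_1\sin\theta_1,\ x_2\cos\theta_2,\ x_2\sin\theta_2),
\qquad (z,x_1,x_2)\in\Hy^2 .
\]
In these coordinates
\begin{equation}
\label{warp}
g=g_{\Hy^2}+\varphi_1^2\,d\theta_1^2+\varphi_2^2\,d\theta_2^2,
\qquad \varphi_i=\varphi(x_i).
\end{equation}
Where only one term is nonzero, the same formula holds locally: take the second plane far away.

The symmetries $\theta_i\mapsto\text{const}-\theta_i$ show that the curvature operator of (\ref{warp}) preserves each of the four subspaces
\[
\Lambda^2T\Hy^2,\qquad T\Hy^2\wedge\partial_{\theta_1},\qquad
T\Hy^2\wedge\partial_{\theta_2},\qquad \R\,\partial_{\theta_1}\wedge\partial_{\theta_2}.
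\]
By the warped product formulas it is given on them by
\[
-1,\qquad -\frac{\operatorname{Hess}\varphi_1}{\varphi_1},\qquad
-\frac{\operatorname{Hess}\varphi_2}{\varphi_2},\qquad
-\frac{\langle\nabla\varphi_1,\nabla\varphi_2\rangle}{\varphi_1\varphi_2}.
\]
On $\Hy^2$ we have $\operatorname{Hess}x_i=x_i\,g_{\Hy^2}$ and $\langle\nabla x_1,\nabla x_2\rangle=x_1x_2$. Hence
\begin{align*}
\operatorname{Hess}\varphi_i&=\varphi''(x_i)\,dx_i^2+x_i\varphi'(x_i)\,g_{\Hy^2},\\
\langle\nabla\varphi_1,\nabla\varphi_2\rangle&=x_1\varphi'(x_1)\cdot x_2\varphi'(x_2).
\end{align*}
So the curvature operator is nonpositive, and it is negative away from the new facets.

The local model is invariant under $x_i\mapsto-x_i$. It is also invariant under the hyperbolic reflections in the old facets through the point in question, since these preserve the planes of the nearby marked faces. Thus $\widehat P$, with all its facets as mirrors, is a smooth Riemannian orbifold. Its orbifold fundamental group is $W_{\Gamma(L,E)}$. If there are $N$ facets, every local group injects into the abelianization $(\Z/2)^N$. The corresponding finite cover is therefore a closed manifold.
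\end{proof}

\begin{remark}
The form of $g$ is taken from Abresch and Schroeder \cite{AS}. They use a Poincar\'e series in place of our cut-off, and obtain real analytic metrics on blow-ups of this kind. Their harder estimates are not needed here.
\end{remark}

\section{Prescribing the Degree in Dimension Four}
\label{degree}

In this section we choose $P$ and $E$ so as to obtain any given degree. We first recall Levcovitz's formula for the divergence of $W_\Gamma$.

A set of vertices of $\Gamma$ is {\em wide} if it induces a join of two graphs, neither of them complete. It is a {\em strip} if it induces the join of a nonadjacent pair with a nonempty complete graph. Call two sets {\em linked} if their intersection contains a nonadjacent pair. Let $\Lambda_0$ consist of the maximal wide sets, together with the maximal strips which lie in no wide set. Linking generates an equivalence relation on $\Lambda_i$, and the members of $\Lambda_{i+1}$ are the unions of its classes. If $\Gamma$ has a wide set, its {\em hypergraph index} is the least $h$ such that the whole vertex set belongs to $\Lambda_h$.

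\begin{theorem}[Levcovitz \cite{Lev}]
\label{lev}
If $\Gamma$ has finite hypergraph index $h$, then the divergence of $W_\Gamma$ is $r^{h+1}$.
\end{theorem}

Let $\Gamma=\Gamma(L,E)$. The {\em star} $\St(e)$ of a marked edge $e$ is the set of vertices $\sigma$ of $\Gamma$ for which $\sigma\cup e$ spans a simplex. It is wide. Indeed, the two ends of $e$ are adjacent to all its other members, and these include the link of $e$ in $L$, which is an induced cycle of $L$ of length at least five.

\begin{lemma}[the spreading process]
\label{spread}
Suppose $E=E_0\sqcup E_1$, where $E_0$ is nonempty and connected under crossing, and the edges of $E_1$ cross no marked edge. Let $S_1=\bigcup_{e\in E_0}\St(e)$. Obtain $S_{i+1}$ from $S_i$ by adding
\begin{itemize}
\item[(a)] every vertex of $\Gamma$ with two nonadjacent neighbors in $S_i$, and
\item[(b)] every star $\St(e)$, $e\in E_1$, which is linked to $S_i$.
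\end{itemize}
Then $\Lambda_0$ consists of stars and strips, and for $i\ge1$ the family $\Lambda_i$ consists of $S_i$ together with some stars and strips.
\end{lemma}

\begin{proof}
Call $\sigma,\tau$ {\em far} if $\sigma\cup\tau$ does not span a simplex. A nonadjacent pair in $\Gamma$ is either far or is the pair of ends of a marked edge. We use the following observation.

\smallskip
$(*)$ {\em If $\sigma,\tau$ are far, and each of $\omega,\omega'$ spans a simplex with $\sigma$ and a simplex with $\tau$, then $\omega\cup\omega'$ spans a simplex.}
\smallskip

\noindent
To see this, pick distinct vertices $u\in\sigma$ and $u'\in\tau$ which are not adjacent in $L$. All vertices of $\omega\cup\omega'$ are common neighbors of $u$ and $u'$. They are pairwise adjacent because $L$ has no induced $4$-cycle.

Every wide set lies in a star. By $(*)$, one of its two join factors contains no far pair. That factor then contains the ends of a marked edge $e$, and every member of either factor spans a simplex with $e$.

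Call an induced path of length two a {\em hinge}. Every hinge lies in a member of $\Lambda_0$, and every strip is a union of hinges with the same ends. We may therefore compute $\Lambda_1$ from the family of all stars and all hinges.

Crossing edges have linked stars. Conversely, suppose $\St(e)$ and $\St(e')$ are linked. If they share a far pair, then $e$ and $e'$ are equal or cross, by $(*)$. If they share the ends of a marked edge $e''$, then each of $e,e'$ equals or crosses $e''$. In the same way, a hinge with both ends in $\St(e)$ lies in $\St(e)$ or in the star of an edge crossing $e$. Finally, if a nonadjacent pair lies in no star, then its common neighbors are pairwise adjacent, since otherwise it would lie in a wide set. The hinges with these ends, if there are any, make up a strip.

It follows that $\Lambda_1$ consists of $S_1$, the stars of the edges in $E_1$, and some strips. No two members other than $S_1$ are linked to each other. So at each later step, all that happens is that $S_i$ absorbs the members linked to it. This is the rule given by (a) and (b).
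\end{proof}

\subsection*{The polytopes}
Reflect the right-angled $120$-cell repeatedly in a pair of opposite facets, to get a row of $m$ copies. Their union is a compact right-angled polytope. Its dual $L_m$ consists of $m$ copies of the $600$-cell, joined in a row by deleting antipodal vertices and identifying their links.

Let $I$ be the icosahedron. Seen from one of its vertices, the other vertices of the $600$-cell, apart from the antipode, lie at the spherical distances
\[
36^\circ,\ 60^\circ,\ 72^\circ,\ 90^\circ,\ 108^\circ,\ 120^\circ,\ 144^\circ .
\]
They lie in the directions of the vertices, faces, vertices, edges, vertices, faces and vertices of $I$, respectively. Two vertices are adjacent when they are $36^\circ$ apart (see \cite{Co}).

So the vertices of $L_m$ fall into {\em layers} $0,1,\dots,6m$, together with two poles, which form layers $-1$ and $6m+1$. For $0\le j\le 6m$, layer $j$ has a vertex $v_j$ for each vertex $v$ of $I$ if $j$ is even. It has a vertex $f_j$ for each face $f$ if $j\equiv\pm1$, and a vertex $e_j$ for each edge $e$ if $j\equiv3$. All congruences are modulo $6$. Each pole is adjacent to the whole of the layer next to it. Up to the substitutions $j\mapsto j+6$ and $j\mapsto 6-j$, the other edges of $L_m$ are as follows.
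\[
\begin{array}{ll@{\qquad}ll}
v_0w_0 & \text{if $vw$ is an edge}, & v_0f_1,\ f_1v_2 & \text{if } v\in f,\\
f_1g_1 & \text{if $f,g$ share an edge}, & f_1e_3 & \text{if } e\subset f,\\
e_3e'_3 & \text{if $e,e'$ lie in a face}, & v_2e_3 & \text{if } v\in e,\\
v_0v_2,\ v_2v_4 & \text{for all } v.
\end{array}
\]

For each edge $e=ab$ of $I$, name its two faces $f=abp$ and $g=abq$. Let $f'$ and $f''$ be the faces other than $f$ on $bp$ and $ap$. From the list we read off the following links, each in cyclic order.
\begin{equation}
\label{links}
\begin{array}{c|l}
\text{edge} & \text{link}\\ \hline
a_0b_0 & p_0,\ f_1,\ g_1,\ q_0,\ g_{-1},\ f_{-1}\\
a_0a_2 & \text{the five faces at $a$, in layer } 1\\
f_1g_1 & a_0,\ b_0,\ b_2,\ e_3,\ a_2\\
a_2e_3 & f_1,\ g_1,\ (aq)_3,\ a_4,\ (ap)_3\\
p_0f_1 & a_0,\ b_0,\ f'_1,\ p_2,\ f''_1
\end{array}
\end{equation}
The same substitutions apply. At either end of $L_m$, the pole replaces two of the faces in the first row. Two marked edges cross exactly when one is an edge of the link of the other.

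\subsection*{The markings}
Take the vertices of $I$ to be the cyclic permutations of $(0,\pm1,\pm\frac{1+\sqrt5}{2})$. Call the six edges parallel to the coordinate axes {\em special}, and likewise the twelve faces which contain them. Each vertex of $I$ lies on one special edge, and is opposite the special edge in one special face. So it lies in three special faces. Each of the eight other faces borders three special faces.

Fix an integer $s$ with $3\le s\le 8$ and $s\le 6m+1$. Let $E(m,s)$ consist of the special edges $a_jb_j$ in each of the layers $j=0,6,\dots,6m$, together with the families $F_3,\dots,F_s$ below.
\[
\begin{array}{ll}
F_3: & v_0v_2 \text{ for all } v, \text{ and } f_1g_1 \text{ for all } e;\\
F_4: & a_2e_3 \text{ and } b_2e_3 \text{ for special } e;\\
F_5: & a_4(ap)_3 \text{ and } b_4(bq)_3 \text{ for special } e;\\
F_6: & v_4v_6 \text{ for all } v, \text{ and } f_5g_5 \text{ for nonspecial } e;\\
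F_7: & f_5g_5 \text{ for special } e;\\
F_8: & p_6f_7 \text{ and } q_6g_7 \text{ for special } e.
\end{array}
\]

To see that this is a marking, we check at each vertex that the other ends of the marked edges are pairwise nonadjacent. In layers $1$ and $5$ they are neighbors of a vertex in the graph of the dodecahedron, which has no triangles. In layers $2$ and $4$ there are at most two, and they are three layers apart. In layer $3$ they all lie in layer $2$ (at a special edge of $I$) or all in layer $4$ (at a nonspecial one), and these layers contain no edges. At $v_0$ they are $v_2$ and $w_0$, where $vw$ is special. At $v_6$ they are among $v_4$, $w_6$ and $f_7$, where $f$ is the special face in which $v$ is opposite the special edge; note that $w\notin f$. Every other vertex lies on at most one marked edge.

Let $E_0$ consist of $F_3,\dots,F_s$, the special edges in layer $0$, and, if $s\ge7$, the special edges in layer $6$. By the first row of (\ref{links}), the remaining marked edges cross no marked edge.

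The table also shows that $E_0$ is connected under crossing. Since $f_1g_1$ crosses $a_0a_2$ and $b_0b_2$, the family $F_3$ is connected. So is $F_6$, because the nonspecial edges of $I$ form a connected graph. For a special edge $e$ there is a chain of successive crossings
\[
a_0b_0,\quad f_1g_1,\quad a_2e_3,\quad a_4(ap)_3,\quad f_5f''_5,\quad
a_4a_6,\quad f_5g_5,\quad a_6b_6,\quad p_6f_7 ,
\]
and a similar one with $b,q,g$ in place of $a,p,f$. The members of $E_0$ form an initial segment of each chain, and the chains contain every member of $E_0$ outside $F_3$ and $F_6$. So Lemma \ref{spread} applies.

\begin{lemma}[one layer per step]
\label{clock}
The graph $\Gamma(L_m,E(m,s))$ has hypergraph index $6m+2-s$.
\end{lemma}

\begin{proof}
Say that $S_i$ has {\em level} $j$ if the vertices of $L_m$ in $S_i$ are exactly those of the layers up to $j$, except that when layer $j$ is a layer of faces, some nonspecial faces in it may be missing.

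First, $S_1$ has level $s$. By (\ref{links}), the stars of $F_3$ and of the special edges in layer $0$ cover layers $-1$ to $3$. The stars of $F_4$ add layer $4$. Those of $F_5$ add part of layer $5$, including all its special faces. Those of $F_6$ add the rest of layer $5$, and layer $6$. When $s\ge7$, the stars of the special edges in layer $6$ add the special faces of layer $7$, or the pole if $m=1$. Those of $F_8$ add the rest of layer $7$, and layer $8$.

Now suppose $S_i$ has level $j\le6m$. We show that $S_{i+1}$ has level $j+1$.

An edge of $E_1$ lies in a layer $l\equiv0$. Its star lies in layers $l-1$, $l$ and $l+1$, and meets layer $l-1$ in an unmarked edge. So rule (b) adds nothing unless $j\equiv0$. In that case it adds the stars of the special edges in layer $j$, and with them the special faces in layer $j+1$, or the pole.

Rule (a) can be read in $L_m$. If a marked edge $e$ belongs to $S_i$ as a vertex of $\Gamma$, then by induction so does $\St(e)$, which contains all its neighbors. A common neighbor of the two ends of a marked edge lies in the star of that edge, so it has already been accounted for. And no marked edge has exactly one end in $S_i$. Hence the further vertices of $L_m$ which are added are those with two neighbors in $S_i$ that are nonadjacent, both notions being taken in $L_m$.

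Edges of $L_m$ join layers at most two apart. The neighbors in layer $j$ of a vertex in layer $j+2$ form a simplex: a vertex if $j$ is even, an edge if $j\equiv1$, a triangle if $j\equiv3$, and the empty set if $j\equiv5$. So nothing above layer $j+1$ is added. This finishes the case $j\equiv0$.

If $j\equiv2$ or $4$, then layer $j$ contains no edges, and each vertex of layer $j+1$ has at least two neighbors in it. So all of layer $j+1$ is added.

If $j$ is odd, the neighbors in layer $j$ of a vertex of layer $j+1$ form an induced pentagon. At least three of them are in $S_i$, so that vertex is added. A face missing from layer $j$ is added too, since its three neighbors in that layer are special and pairwise nonadjacent.

Thus $S_i$ has level $s+i-1$. It first contains the last pole when $i=6m+2-s$. At that step the last stars are absorbed, so $S_i$ is the whole vertex set. No star or strip contains both poles, and the claim follows from Lemma \ref{spread}.
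\end{proof}

\begin{theorem}[every degree in dimension four]
\label{main}
For every integer $d\ge2$ there is a closed smooth Riemannian $4$-manifold $M_d$ of nonpositive sectional curvature, negatively curved on an open dense set, such that
\[
\dv_0(\widetilde{M_d})\asymp r^d .
\]
\end{theorem}

\begin{proof}
The number $6m+2-s$ takes the values $1,\dots,5$ when $m=1$, and the values $6m-6,\dots,6m-1$ when $m\ge2$. Choose $m$ and $s$ so that it equals $d-1$, and combine Lemma \ref{clock} with Theorems \ref{metric} and \ref{lev}.
\end{proof}

\begin{remark}
A single $120$-cell already gives the degrees $2$ through $6$. The cubic example has $m=1$ and $s=6$.
\end{remark}

\section{Sliding Discs Along Detours}
\label{slide}

In this section we compute $\dv_k(X\times\R^k)$. The spheres used for the lower bound are the suspensions of \cite{BF}. The upper bound uses the averaging method of Federer and Fleming.

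\begin{theorem}[a product formula]
\label{product}
Let $X$ be a Hadamard manifold with $\dv_0(X)\asymp r^d$, where $d>1$. Then $\dv_k(X\times\R^k)\asymp r^{k+d}$ for every $k\ge1$.
\end{theorem}

\begin{proof}
We begin with the lower bound. Choose points $a,b$ on the $r$-sphere of $X$ whose distance $D$, in the path metric of $X\setminus B(\rho r/2)^\circ$, is at least $cr^d$. For large $r$ we have $D>4r$. Let $\psi$ be the distance from $a$ in that path metric. The rays from $x_0$ through $a$ and $b$, multiplied by $\R^k$, are two flat half-spaces. They meet $S(r)$ in two round hemispheres with a common equator. These form a $k$-sphere of volume $\vol(S^k)r^k$.

Let $\widehat f=(\widehat f_X,\widehat f_E)$ fill this sphere outside $B(\rho r)^\circ$. Take a continuous function $\chi:\R^k\to[0,1]$ which equals $1$ for $|y|\le\rho r/4$ and $0$ for $|y|\ge\rho r/2$. Where $|\widehat f_E|\le\rho r/2$, the point $\widehat f_X$ lies in the interior of the domain of $\psi$. So
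\[
G=\Bigl(\chi(\widehat f_E)\,\bigl(\psi(\widehat f_X)-D/2\bigr),\ \widehat f_E\Bigr)
\]
is a continuous map $B^{k+1}\to\R\times\R^k$. It sends the two hemispheres to the graphs of a nonpositive and a nonnegative function. By degree, its image contains the region between these graphs, and hence the cylinder
\[
(-D/2+r,\ D/2-r)\times\{|y|<\rho r/4\}.
\]
Over this cylinder, $G$ is $\widehat f$ followed by a locally $1$-Lipschitz map. Therefore $\vol(\widehat f)\ge cr^kD$.

For the upper bound, let $f=(f_X,f_E):S^k\to S(r)$ have volume at most $Ar^k$. We may assume $f$ is smooth, at the cost of a homotopy of arbitrarily small volume. By averaging over the ball of radius $r/10$ in $\R^k$, we find in it a regular value $v$ of $f_E$ such that
\[
\#f_E^{-1}(v)\le C,\qquad
\int_{S^k}\Bigl(\frac{2r}{|f_E-v|}\Bigr)^{k-1}\operatorname{Jac}f\ \le\ Cr^k .
\]
The weight in this integral is integrable on $S^k$. So by a change on arbitrarily small discs, which keeps these estimates, we can make $f_X$ constant near each point of $f_E^{-1}(v)$. Call the constant values $x_1,\dots,x_N$. Their distances from $x_0$ lie between $r/2$ and $r$. For small $\eta$, the preimage under $f_E$ of the $\eta$-ball about $v$ consists of discs $D_1,\dots,D_N$, each mapped diffeomorphically, with $f_X=x_j$ on $D_j$. Let $\Omega$ be the rest of $S^k$, and let $Q$ be the ball of radius $2r$ about $v$. We contract $f$ in three steps.

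\smallskip
(1) {\em Expanding in $\R^k$.} Let $p:Q\to Q$ dilate the $\eta$-ball onto $Q$, and project the rest of $Q$ radially to $\partial Q$. Move $f_E$ linearly to $p\circ f_E$. This does not decrease the distance from $(x_0,v)$, so it takes place outside $B(r/2)$. At a point $y$ outside the $\eta$-ball, $k-1$ directions are stretched by at most $2r/|y-v|$, and no other direction is stretched. Each $D_j$ has volume at most $\vol(Q)$ throughout. So all the intermediate maps have volume at most $Cr^k$, and the homotopy has volume at most $Cr^{k+1}$. Now $D_j$ is mapped onto $\{x_j\}\times Q$, and $\Omega$ is mapped into $X\times\partial Q$.

\smallskip
(2) {\em Sliding the discs.} Fix a point $x_*$ on the $r$-sphere of $X$. For small $\rho$ we can join $x_j$ to $x_*$ outside $B(\rho r)^\circ$ by a path $\gamma_j$ of constant speed and length at most $Cr^d$. After nearest point projection we may assume that $\gamma_j$ lies in $B(r)$. The geodesic homotopy $\Delta_j$ from $\gamma_j$ to the segment $[x_j,x_*]$ then has area at most $Cr^{d+1}$.

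Reparametrize the sphere so as to insert a collar between each $D_j$ and $\Omega$, on which the map does not depend on the collar coordinate. Keeping the $\R^k$ coordinate fixed, move the $X$ coordinate to $x_*$ as follows. On $D_j$ follow $\gamma_j$; on $\Omega$ follow geodesics; on the $j$th collar interpolate by $\Delta_j$. The disc avoids $B(\rho r)^\circ$ because of its $X$ coordinate, and the other parts avoid it because they stay in $X\times\partial Q$. The three kinds of pieces contribute volumes at most
\[
Cr^k\cdot r^d,\qquad Cr^k\cdot r,\qquad Cr^{k-1}\cdot r^{d+1}.
\]

\smallskip
(3) {\em Contracting in a flat.} The sphere now lies in the $k$-dimensional ball $\{x_*\}\times Q$, where it contracts with zero volume.

\smallskip
Since $N\le C$, the total volume is at most $Cr^{k+d}$.
\end{proof}

\begin{cor}[every degree for every $k$]
\label{allk}
For all integers $k\ge0$ and $d\ge k+1$ there is a closed nonpositively curved Riemannian manifold of dimension $k+4$ whose universal cover has $\dv_k\asymp r^d$.
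\end{cor}

\begin{proof}
For $d\ge k+2$ take the product of $M_{d-k}$ with a flat $k$-torus. For $d=k+1$ take a flat torus; this case is included in Theorem \ref{below} below.
\end{proof}

\section{Flowing Spheres Toward a Random Chamber}
\label{flow}

In this section we show that below the rank all the $\dv_k$ are Euclidean. We first push the sphere into the walls of the Weyl chambers at $x_0$. From there, the flow toward a randomly chosen point at infinity is very unlikely to come near $x_0$. The use of random flats in filling problems comes from Leuzinger and Young \cite{LY}.

\begin{theorem}[Euclidean fillings below the rank]
\label{below}
Let $X=Y\times X_1\times\dots\times X_l$, where $Y$ is a point or a symmetric space of noncompact type, and the $X_i$ are Hadamard manifolds of positive dimension with bounded curvature. Put $\nu=\operatorname{rank}Y+l$. Then $\dv_k(X)\asymp r^{k+1}$ for $0\le k\le\nu-2$.
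\end{theorem}

\begin{proof}
There is a $(k+1)$-flat through $x_0$. Projecting onto it shows that its round $r$-sphere needs filling volume at least $cr^{k+1}$. So only the upper bound requires proof.

Write $Y=G/K$ with basepoint $y_0$, and write $y\in Y$ as $\kappa\exp(H)y_0$, with $\kappa\in K$ and $H$ in the closed positive chamber. Define a Lipschitz map $u:X\to[0,\infty)^\nu$ whose coordinates are the values of the simple roots on $H$ and the distances to the basepoints in the $X_i$. Its largest coordinate is comparable to $d(x,x_0)$.

If $0\le t\le u(x)$ coordinatewise, let $x[t]$ be the point with coordinates $t$ which has the same $\kappa$ as $x$ and the same directions in the $X_i$. It is well defined, because the stabilizer of $H$ in $K$ fixes the smallest closed face of the chamber containing $H$. We claim that
\begin{equation}
\label{lip}
d(x[t],x'[t'])\le C\bigl(d(x,x')+|t-t'|\bigr).
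\end{equation}
It is enough to see that $x\mapsto x[\min(t,u(x))]$ is uniformly Lipschitz for fixed $t$. On $X_i$ this map is the projection onto a ball. On $Y$ it is continuous, and off a set of codimension at least two the metric has the polar form
\[
|dH|^2+\sum_{\beta>0}\sinh^2\beta(H)\,|d\kappa|_\beta^2 .
\]
The map is Lipschitz in $H$, and it increases no positive root $\beta(H)$. This proves (\ref{lip}).

Choose $c_0$ so that $\max u\ge2c_0r$ on $S(r)$. Choose $\epsilon_0$ so that a point with some coordinate at least $c_0r$ lies outside $B(2\epsilon_0r)$. Let $f:S^k\to S(r)$ have volume at most $Ar^k$.

\smallskip
(1) {\em Pushing into the walls.} For $w\in[0,c_0r]^\nu$ put
\[
b=u+w-\bigl(\min_j(u_j+w_j)\bigr)(1,\dots,1),\qquad
t=\min\Bigl(u,\ \frac{c_0r}{\max b}\,b\Bigr).
\]
The set of $w$ for which $b=0$ somewhere on $f(S^k)$ has dimension at most $k+1<\nu$. So $t\circ f$ is Lipschitz for almost all $w$. One coordinate of $t$ is $0$. At an index $i$ maximizing $u_i+w_i$ we have $u_i\ge c_0r=t_i$. Hence the homotopy $x[(1-\tau)u(x)+\tau t(x)]$, applied to $f$, stays outside $B(2\epsilon_0r)$. It also stays inside $B(r)$.

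By (\ref{lip}), each stage of this homotopy has local Lipschitz constant at most $C(1+r/\max b)$. For fixed $x$ and uniformly random $w$, the probability that $\max b\le\lambda r$ is at most $C\lambda^{\nu-1}$. Since $k<\nu-1$, the $k$th power of the Lipschitz constant has bounded mean. So for some $w$ the homotopy has volume at most $Cr^{k+1}$, and ends at a map $f_1$ of volume at most $Cr^k$.

\smallskip
(2) {\em Flowing.} Fix a unit vector at $x_0$ with a nonzero component in each $X_i$ and a regular component in $Y$. Rotate it by a Haar random element of $K$, and let $\xi$ be its point at infinity. Move $f_1$ toward $\xi$ at unit speed for time $3r$. The result lies within distance $r$ of a point of $S(3r)$; cone it to that point. These two homotopies have volume at most $Cr^{k+1}$, and the cone misses $B(r)$.

We claim that there are $\epsilon,\delta>0$, depending only on $X$, with the following property. For each $x\in f_1(S^k)$, the ray from $x$ to $\xi$ meets $B(\epsilon r)^\circ$ with probability at most $Ce^{-\delta r}$.

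Up to time $\epsilon_0r$ the ray is outside $B(\epsilon_0r)$. For later times $\tau$ we use the vanishing coordinate of $x$. If this belongs to some $X_i$, then in that factor the ray starts at the basepoint. So it has distance at least $c_1\tau$ from $x_0$, for a fixed $c_1\in(0,1)$.

Suppose instead that the $Y$ component of $x$ is $y=\kappa\exp(H)y_0$, and that $\alpha(H)=0$ for a simple root $\alpha$. Almost surely the chamber at infinity of $Y$ determined by $\xi$ is opposite to the one determined by $\kappa$. By the Bruhat decomposition, the flat joining the two is the image of the standard flat under $\kappa n$, for a unique $n$ in the unipotent group fixing the positive chamber. Put $D=d(y_0,ny_0)$. Asymptotic rays do not move apart, so $y$ is within $D$ of $\kappa n\exp(H)y_0$. For the same reason, the $Y$ component of our ray stays within $D$ of
\[
\kappa n\exp(H-\tau H')y_0 ,
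\]
where $H'$ is a fixed vector in the open positive chamber. Since $\alpha(H-\tau H')=-\tau\alpha(H')$, we have $|H-\tau H'|\ge c_1\tau$ after decreasing $c_1$. So the ray has distance at least $c_1\tau-2D$ from $x_0$. With $\epsilon=c_1\epsilon_0/3$, it misses $B(\epsilon r)^\circ$ unless $D>\epsilon r$.

In the adjoint representation, the entries of $n$ are fixed rational functions of a Haar random element of $K$, and $D\le C\log\|n\|+C$. Their common denominator is a nonzero real analytic function on $K$. The set where its absolute value is less than $\lambda$ therefore has measure at most $C\lambda^{c}$. Thus $D$ has an exponential tail, and the claim follows.

By Fubini's theorem we can choose $\xi$ so that the part of the whole filling which lies in $B(\epsilon r)^\circ$ has volume at most $Cr^{k+1}e^{-\delta r}$.

\smallskip
(3) {\em Clearing the ball.} For a point $z\in B(1)$ not on the filling, project the ball of radius $\rho r+1$ about $z$ radially to its boundary. Since the curvature is bounded, this map has local Lipschitz constant at most $Ce^{C\rho r}/d(\cdot,z)$. As $k+1<\dim X$, the function $d(x,z)^{-(k+1)}$ has bounded mean over $z$. So for some $z$ the projection multiplies the volume lying in $B(\rho r+2)$ by at most $Ce^{C'\rho r}$, where $C'$ depends only on $X$. If $\rho<\min(\epsilon,\delta/C')$ and $r$ is large, the result is a filling outside $B(\rho r)^\circ$ of volume at most $Cr^{k+1}$.
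\end{proof}

The {\em geometric rank} of a nonpositively curved manifold is the least dimension of the space of parallel Jacobi fields along a geodesic. For a symmetric space it is the usual rank.

\begin{theorem}[detecting the geometric rank]
\label{rank}
Let $X$ be the universal cover of a closed nonpositively curved Riemannian manifold of geometric rank $\nu$. Then $\dv_k(X)\asymp r^{k+1}$ for $k\le\nu-2$. If $X$ is not flat, then $\dv_{\nu-1}(X)\succeq r^{\nu+1/2}$.
\end{theorem}

\begin{proof}
By the de Rham decomposition and the rank rigidity theorem of Ballmann and Burns--Spatzier (see \cite{Ba,BS}), $X$ is a product as in Theorem \ref{below}, with the same $\nu$, in which each $X_i$ is a line or has geometric rank one. This gives the first statement.

Each $X_i$ which is not a line has an isometry with an axis $\ell_i$ that bounds no flat half-plane \cite{Ba}. By \cite{BeF}, the nearest point projection $\pi_i:X_i\to\ell_i=\R$ sends all balls disjoint from $\ell_i$ to sets of uniformly bounded diameter. Let $F$ be the $\nu$-flat which is the product of these axes, the factors which are lines, and a maximal flat $F_Y\subset Y$. Take $x_0\in F$. We construct a Lipschitz map $\Psi:X\to F$, at bounded distance from the nearest point projection, which multiplies $\nu$-dimensional volume at $x$ by at most $C\,d(x,F)^{-1/2}$.

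On a line use the identity. On a factor $X_i$ with axis $\ell_i$, let $d'$ be the path metric obtained by dividing the length element by $1+d(\cdot,\ell_i)$. Paths of $d'$-length at most $1/4$ have uniformly bounded projections, so $|\pi_i(x)-\pi_i(y)|\le Cd'(x,y)+C$. Use the function
\[
\psi_i(x)=\inf_y\bigl(\pi_i(y)+Cd'(x,y)\bigr).
\]
It differs from $\pi_i$ by at most $C$, and its local Lipschitz constant is at most $C/(1+d(x,\ell_i))$.

On $Y$ use the projection to $F_Y$ itself. Consider a point at distance $s\ge2$ from $F_Y$, along a normal geodesic with initial unit vector $v$. A tangent vector there of length at most $1$ is $J(s)$, for a Jacobi field $J$ with $J(0)$ tangent and $J'(0)$ normal to $F_Y$. Its projection is $J(0)$. The function $|J|^2$ is convex and has derivative $0$ at $0$, so its derivative at $1$ is at most $1/(s-1)$. In a parallel frame this gives
\[
\int_0^1\bigl(|J'|^2+|[v,J]|^2\bigr)\le C/s,
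\qquad\text{and so}\qquad |[v,J(0)]|\le Cs^{-1/2}.
\]
Since $F_Y$ is maximal, $\operatorname{ad}v$ is nonzero on its tangent space, with norm bounded below by compactness. So the unit ball projects into a slab of width $Cs^{-1/2}$.

Let $\Psi$ be the product of these maps. In at least one factor, the distance from $x$ to the chosen flat or axis is comparable to $d(x,F)$. This gives the stated bound on volume.

Now let $\widehat f$ fill the round sphere $F\cap S(r)$ outside $B(\rho r)^\circ$. For large $r$, the map $\Psi\circ\widehat f$ covers $F\cap B(\rho r/4)$, by degree. The points of the filling which map to that ball have distance at least $\rho r/2$ from $F$. Hence $cr^\nu\le Cr^{-1/2}\vol(\widehat f)$.
\end{proof}

\begin{remark}
The flat $F$ is a Morse flat in the sense of Huang, Kleiner and Stadler \cite{HKS}, who relate this property to super-Euclidean divergence in general. When $\nu=1$, or when $F$ has maximal dimension, stronger lower bounds are in \cite{KL,Leu,We}. The manifold $M_d\times T^{\nu-1}$ has geometric rank $\nu$ and $\dv_{\nu-1}\asymp r^{\nu-1+d}$. So every integer degree allowed by Theorem \ref{rank} occurs.
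\end{remark}

\section{Questions}
\label{questions}

Our construction for $\dv_0$ is confined to dimension four, because there are no compact right-angled polytopes in $\Hy^n$ for $n\ge5$. It also produces only integer degrees.

\begin{question}
Does $\dv_0\asymp r^d$ occur, for every integer $d\ge3$, among closed nonpositively curved Riemannian manifolds of each dimension $n\ge5$?
\end{question}

\begin{question}
Can such a manifold have $\dv_0\asymp r^\alpha$ with $\alpha$ not an integer, or divergence strictly between polynomial and exponential?
\end{question}

\begin{question}
Suppose that the geometric rank of such a manifold is $\nu$, and that its largest flats have dimension $\mu>\nu$. Which sequences $\dv_{\nu-1},\dots,\dv_{\mu-1}$ are possible?
\end{question}

\end{document}
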